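\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Linking of holomorphic tori]{Simply Connected Symplectic Four-Manifolds Are Not Determined by Their Seiberg--Witten Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Seiberg--Witten invariants of a symplectic four-manifold count pseudoholomorphic curves according to their homology classes. We show that the linking between holomorphic tori of square zero gives a further deformation invariant.

We use it to find infinitely many symplectic manifolds homeomorphic to the K3 surface, no two of which are symplectomorphic or even deformation equivalent, although their Seiberg--Witten invariants, Chern classes and symplectic classes agree. They are all symplectic sums of the same two manifolds along the same tori. We obtain similar families in many other homeomorphism types, and among strong symplectic cobordisms.
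\end{abstract}

\maketitle

\section{The Result and Some Consequences}

Seiberg--Witten theory assigns to a closed, oriented, simply connected four-manifold $X$ with $b^+>1$ an element $SW_X$ of the group ring $\Z[H^2(X;\Z)]$, defined up to an overall sign. When $X$ is symplectic, Taubes proved that the canonical class has coefficient $\pm1$ \cite{T1}, and that every coefficient is a count of pseudoholomorphic curves \cite{Tbook}. The first fact has counterparts for fillings \cite{KM} and for cobordisms \cite{MR}. The most general of these is Echeverria's theorem that the monopole contact invariant is natural under strong symplectic cobordisms \cite{E}.

These results compute gauge theory from symplectic geometry. We are concerned with how much is lost in the process. Call $(X,\omega)$ and $(X',\omega')$ \textbf{deformation equivalent} if there is a diffeomorphism $f:X\to X'$ such that $f^*\omega'$ is joined to $\omega$ by a path of symplectic forms. Call them \textbf{SW-equivalent} if there is an orientation preserving homeomorphism $h:X\to X'$ with
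\[
h^*[\omega']=[\omega],\qquad h^*c_1(\omega')=c_1(\omega),\qquad h^*SW_{X'}=\pm SW_X .
\]
The \emph{completeness question} asks whether, for simply connected manifolds,
\[
\text{SW-equivalent}\ \overset{?}{\Longrightarrow}\ \text{deformation equivalent}.
\]
We answer it in the negative.

\begin{thm}\label{main}
There are closed symplectic four-manifolds $(Z_n,\omega_n)$, $n=0,1,2,\dots$, homeomorphic to the K3 surface, such that any two are SW-equivalent and no two are deformation equivalent. They are symplectic sums of one pair of manifolds along one pair of tori, and differ only in the identification of the normal bundles.
\end{thm}

The phenomenon is not special to K3.

\begin{thm}\label{general}
Let $X$ be a closed, simply connected, minimal symplectic four-manifold with $b^+>1$. Suppose it contains a symplectic torus of square zero with simply connected complement. Then there are infinitely many minimal symplectic manifolds homeomorphic to $X$ which are pairwise SW-equivalent and pairwise not deformation equivalent.
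\end{thm}

Some history will put these statements in context. Fintushel and Stern found symplectic four-manifolds with finite cyclic fundamental group and equal Seiberg--Witten invariants, and told them apart by the invariants of their universal covers \cite{FS2}. In the simply connected case there have long been many candidates, such as knot surgeries on fibered knots with equal Alexander polynomials \cite{FS1}, the families in \cite{FS3}, and the Horikawa surfaces discussed in \cite{A}. To our knowledge no such pair had been distinguished. The inequivalent symplectic forms of McMullen--Taubes, Smith and Vidussi \cite{MT,S,V} are detected by $c_1$ together with $SW_X$.

Each $Z_n$ is a knot surgery on K3 using the figure-eight knot. The definition in \cite{FS1} leaves a choice of gluing map which does not affect the Seiberg--Witten invariants. Theorem \ref{main} shows that this choice does affect the symplectic manifold.

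Our invariant refines Taubes's count of tori \cite{T3}, and its computation uses the correspondence between holomorphic tori and fixed points due to Ionel and Parker \cite{IP}. Remembering the smooth isotopy class of a holomorphic curve is not a new idea. It underlies the theory of exceptional spheres \cite{M}, and isotopy classes of surfaces have recently been used to find non-isotopic symplectic forms on ruled surfaces \cite{LWXZ}. Our treatment of several tori at once is modeled on the persistence of periodic orbits in surface dynamics \cite{AF}.

We do not decide whether the $Z_n$ are diffeomorphic. Either answer would have a strong consequence.

\begin{cor}
At least one of the following holds.

a) There are infinitely many pairwise non-diffeomorphic smooth structures on the K3 surface with the same Seiberg--Witten invariants.

b) Some closed simply connected four-manifold carries infinitely many symplectic forms with the same first Chern class, no two of which are deformation equivalent.
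\end{cor}

\begin{proof}
If a) fails, infinitely many $Z_n$ are diffeomorphic to a single manifold $Z$. The Chern classes of the resulting forms lie in the support of $SW_Z$, which is finite.
\end{proof}

Returning to the setting of \cite{E}, we obtain the following.

\begin{cor}
There are a contact three-manifold $(Y,\xi)$ and strong symplectic cobordisms $W_n:(S^3,\xi_{tight})\to(Y,\xi)$, $n\geq0$, no two of which are deformation equivalent relative to a neighborhood of the boundary. Replacing $W_n$ by $W_m$ inside a closed four-manifold with $b^+>1$ never changes $SW$.
\end{cor}

\begin{proof}
All the $Z_n$ contain the complement of a neighborhood of a fiber $F$ in a Kummer surface (Section \ref{kummer}). In the flat coordinates $(x,y,s,t)$, where $F$ is given by fixing $(s,t)$, consider a torus on which $(y,t)$ is constant and one on which $(x,s)$ is constant. For suitable constants they lie in the flat region, miss the neighborhood of $F$, and meet in two points of the same sign. Both are Lagrangian.

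As in \cite{G}, a small deformation of the form supported near these tori makes them symplectic with positive intersections. Smoothing the intersections gives a symplectic surface of square $4$, which has a concave neighborhood. Let $W_n$ be the complement in $Z_n$ of this neighborhood and a Darboux ball. An equivalence relative to the boundary would extend to the closed manifolds, contradicting Theorem \ref{main}. The last assertion is the knot surgery formula \cite{FS1,T4}.
\end{proof}

\section{Outline of the Proof}

Let $A$ be a primitive homology class with $A\cdot A=c_1(A)=0$. For a generic almost complex structure there are finitely many holomorphic tori in the class $A$, each with a sign. The Seiberg--Witten invariants know the sum of these signs. By positivity of intersections the tori are disjoint, so they form a link. To three components we attach a linking number $d(\tau_1,\tau_2;\tau_3)\geq0$.

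When the symplectic form is deformed, the link changes by isotopy and by births and deaths of parallel pairs with opposite signs. Canceling all pairs which the linking numbers cannot tell apart leaves an invariant $\cR(X,\omega,A)$. This is done in Sections \ref{setup} and \ref{invariance}.

In Section \ref{sums} we form the symplectic sum of K3 with a torus bundle over the torus, twisting the gluing map $n$ times. In Section \ref{tori} we choose an almost complex structure for which no torus in the relevant class can enter the neck. The bundle side then contains exactly two tori $\tau_+,\tau_-$, both negative. The tori on the K3 side have signs adding up to $-1$. For each such torus $u$ we find
\[
d(\tau_+,u;\tau_-)=n .
\]
The signed count is $-3$ for all $n$, but this linking number survives cancellation.

The compactness statements we need are proved in the Appendix.

\section{Setting Up the Invariant}\label{setup}

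Homology has integer coefficients, and we identify $H_2$ with $H^2$ for closed manifolds.

Let $X$ be a closed, oriented, simply connected four-manifold and $\tau\subset X$ an oriented embedded torus. Since $H_3(X)=0$, the Thom isomorphism gives an exact sequence
\[
0\longrightarrow H_1(\tau)\longrightarrow H_2(X\setminus\tau)\longrightarrow H_2(X).
\]
The first map sends a loop to its \textbf{rim torus}, the normal circle bundle of $\tau$ over that loop.

\begin{defn}
Let $\tau_1,\tau_2$ be homologous oriented tori disjoint from $\tau_3$. Their \textbf{linking class} $\ell(\tau_1,\tau_2;\tau_3)\in H_1(\tau_3)$ is the element which maps to $[\tau_1]-[\tau_2]$. We put
\[
d(\tau_1,\tau_2;\tau_3)=\dv\ell(\tau_1,\tau_2;\tau_3),
\]
where $\dv$ is the greatest common divisor of the coordinates of a vector in $\Z^2$, and $\dv 0=0$.
\end{defn}

Up to sign, $\ell$ is the intersection of $\tau_3$ with any $3$-chain bounded by $\tau_1-\tau_2$. The number $d$ is unchanged by diffeomorphisms and by isotopies through disjoint tori.

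\begin{defn}
A \textbf{configuration} is a finite set with a sign for each element and a function $d$ from ordered triples of distinct elements to $\Z_{\geq0}$. Two elements $u,v$ are \textbf{twins} if they have opposite signs and if, in every triple containing $u$ but not $v$, replacing $u$ by $v$ does not change $d$. A configuration without twins is \textbf{reduced}.
\end{defn}

\begin{lem}\label{reduce}
Deleting pairs of twins from a configuration until none remain gives a reduced configuration whose isomorphism class does not depend on the choices.
\end{lem}

\begin{proof}
By induction on the size, it suffices to compare two choices for the first pair. If the pairs are disjoint, each remains a pair of twins after the other is deleted. Both choices can therefore be continued to the same configuration.

If the pairs are $\{u,v\}$ and $\{u,w\}$, then $v$ and $w$ have the same sign. In a triple containing $w$ but neither $u$ nor $v$, we can replace $w$ by $u$, and then $u$ by $v$, without changing $d$. So the two deletions give isomorphic configurations.
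\end{proof}

We call the result the \textbf{reduction}. It has the same sum of signs as the original configuration.

\section{Transversality and Invariance}\label{invariance}

\begin{assumption}\label{adm}
The symplectic four-manifold $(X,\omega)$ is closed, simply connected and minimal, with $b^+>1$. The class $A\in H_2(X)$ is primitive, and $A\cdot A=c_1(A)=0$.
\end{assumption}

These conditions persist when $\omega$ is deformed; for minimality see \cite{M}.

Let $J$ be compatible with $\omega$. A $J$-holomorphic map in the class $A$ from a smooth curve of genus one is simple, because $A$ is primitive. By the adjunction formula it is an embedding. Write $\cM(J)$ for the set of images of these maps, with their complex orientations. Since $A\cdot A=0$, positivity of intersections shows that \emph{distinct elements of $\cM(J)$ are disjoint}.

The deformations of $\tau\in\cM(J)$ are governed by a real linear Cauchy--Riemann operator $D_\tau$ of index zero on its normal bundle. We call $J$ \textbf{regular} if every $D_\tau$ is invertible and there are no nonconstant $J$-holomorphic spheres. By standard transversality and Lemma \ref{spheres}, a generic $J$ is regular. For such $J$ the set $\cM(J)$ is finite, by Lemma \ref{compact}.

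Give $\tau$ the sign $(-1)^k$, where $k$ is the mod $2$ spectral flow from $D_\tau$ to an invertible complex linear Cauchy--Riemann operator. With these signs and the linking numbers $d$, the set $\cM(J)$ is a configuration.

\begin{thm}\label{inv}
Up to isomorphism, the reduction $\cR(X,\omega,A)$ of $\cM(J)$ is independent of the regular $J$. It does not change when $\omega$ is deformed through symplectic forms.
\end{thm}

\begin{proof}
Let $\omega_t$, $t\in[0,1]$, be a path of symplectic forms, possibly constant. Let $J_t$ be a generic path of compatible structures with given regular endpoints. By Lemma \ref{spheres} there are no $J_t$-holomorphic spheres. By Lemma \ref{compact} the space
\[
\cM=\{(t,\tau)\mid\tau\in\cM(J_t)\}
\]
is compact. Write $\pi:\cM\to[0,1]$ for the projection and $\tau_p$ for the torus corresponding to $p\in\cM$.

We use the usual description of a generic parametrized moduli space of simple curves \cite{MS,T3}. The space $\cM$ is an oriented $1$-manifold with boundary $\pi^{-1}\{0,1\}$. A point $p$ is critical for $\pi$ exactly when $D_{\tau_p}$ is not invertible, and then $T_p\cM=\ker D_{\tau_p}$. At any other point, the sign of $\tau_p$ is the local degree of $\pi$.

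First we observe that the tori $\tau_q$ are pairwise disjoint for $q$ near a critical point $p$, whatever the values $\pi(q)$. Let $\nu$ span $\ker D_{\tau_p}$. The zeros of $\nu$ count positively and the normal bundle has degree zero, so $\nu$ vanishes nowhere. The nearby tori are graphs of normal sections $\xi_q$, with $\partial_q\xi_q=\nu$ at $q=p$ in a suitable coordinate on $\cM$. Hence $\langle\xi_q,\nu\rangle$ is strictly increasing in $q$ at every point of $\tau_p$, and the graphs are disjoint.

Next we claim that every function $\pi'$ sufficiently $C^1$-close to $\pi$ satisfies
\begin{equation}\label{disjoint}
p\neq q,\quad \pi'(p)=\pi'(q)\quad\Longrightarrow\quad\tau_p\cap\tau_q=\emptyset .
\end{equation}
Otherwise there are functions $\pi_k\to\pi$ and counterexamples $(p_k,q_k)$ converging to some $(p,q)$, with $\pi(p)=\pi(q)$. If $p\neq q$, then $\tau_p$ and $\tau_q$ are distinct holomorphic tori for the same $J_t$. They are disjoint, and so are $\tau_{p_k}$ and $\tau_{q_k}$ for large $k$. If $p=q$, then $p$ is critical for $\pi$ by Rolle's theorem, and the previous paragraph applies. Both cases are contradictory.

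Choose such a $\pi'$ which agrees with $\pi$ near the boundary and is Morse, with distinct critical values. Give each regular point the sign of the local degree of $\pi'$. By \eqref{disjoint}, each regular level of $\pi'$ is a signed link of tori in the class $A$, and so a configuration.

Between critical values the link moves by an isotopy. At a critical value two tori of opposite signs appear or disappear. The short arc of $\cM$ joining them is an isotopy from one to the other in the complement of the remaining tori, so they are twins. By Lemma \ref{reduce}, all regular levels have the same reduction.
\end{proof}

In particular the sum of the signs is a deformation invariant. We denote it by $N(X,A)$.

\section{Twisting the Neck}\label{sums}

\subsection{The local model}

On $T^2\times D^2$ use coordinates $x,y\in\R/\Z$ on the torus and action-angle coordinates $r\geq0$, $\theta\in\R/\Z$ on the disc, so that
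\[
\omega=dx\wedge dy+dr\wedge d\theta .
\]
A symplectic torus of square zero and area one has a neighborhood of this form for each framing of its normal bundle. The formula
\[
\Psi_\rho(x,y,r,\theta)=(x-\rho r,\ y,\ r,\ \theta+\rho y)
\]
preserves $\omega$. For $\rho\in\Z$ it defines a symplectomorphism which changes the framing, and there is a similar map for the $x$ direction. For arbitrary real $\rho$ it is defined up to rotations of the disc. It therefore carries the product complex structure $J^0$ to a well defined compatible structure $J^\rho$, which tends to $J^0$ as $\rho\to0$.

A \textbf{neck} is a region $T^3\times(r_1,r_2)$ with the above symplectic form. Suppose $J$ is a compatible structure on a neck, invariant under translations of $T^3$. The complex line tangent to a level of $r$ is symplectic, so it does not contain $\partial_\theta$. It is thus spanned by vectors
\[
\partial_x+a(r)\partial_\theta,\qquad \partial_y+b(r)\partial_\theta .
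\]
We call $(a(r),b(r))$ the \textbf{slope}. We say that $J$ is a \textbf{barrier} if its slope never lies in $\Z^2$. This condition does not depend on the framing.

The slope of $J^\rho$ is $(0,\rho)$, so $J^\rho$ is a barrier on $\{r>0\}$ when $\rho\notin\Z$. In that case the core $\{r=0\}$ is holomorphic, and its normal operator is the $\bar\partial$ operator of a nontrivial flat unitary line bundle. The core is therefore regular, with sign $+1$.

\begin{lem}\label{interpolate}
Barriers given near the two ends of a neck extend to a barrier on the whole neck.
\end{lem}

\begin{proof}
Join the slopes by a path in the connected set $\R^2\setminus\Z^2$. The compatible linear complex structures preserving a given symplectic plane form a contractible space. So this path lifts to a path of complex structures with the prescribed ends.
\end{proof}

\begin{lem}\label{barrier}
Suppose a closed symplectic four-manifold contains a neck on which $J$ is a barrier. Suppose the class $T$ of the $(x,y)$-torus is not torsion, while the $(x,\theta)$- and $(y,\theta)$-tori are null-homologous. Then no embedded $J$-holomorphic torus in the class $T$ meets the neck.
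\end{lem}

\begin{proof}
Let $\tau$ be such a torus and let $c$ be a regular value of $r|_\tau$. The $1$-cycle $\tau\cap\{r=c\}$ is null-homologous in the level $\{r=c\}$, because $T$ has a representative disjoint from that level.

The restriction of $dr\circ J$ to the level is translation invariant, hence closed, so its integral over this cycle is zero. On the other hand $\tau$ is holomorphic, so $dr\circ J$ is nowhere zero on the oriented cycle and has the same sign everywhere. The cycle must be empty.

By Sard's theorem, if $\tau$ meets the neck then it lies in a level. It is then a closed leaf of the linear foliation with slope $(a,b)$. As $(a,b)\notin\Z^2$, it covers the $(x,y)$-torus with some degree $k>1$. Its class is $kT\neq T$, a contradiction.
\end{proof}

\subsection{A torus bundle with three sections}

Choose a smooth function $g:\R\to\R$ with these properties:
\begin{itemize}
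\item $g(p+1)=g(p)+1$, and $g(p)=-p$ near $0$;
\item on $[-\frac12,\frac12]$ we have $|g|\leq\frac12$, and the zeros of $g$ are $0$ and $\pm\frac14$;
\item $g'(\pm\frac14)>0$.
\end{itemize}
Define an area preserving diffeomorphism of $\R^2/\Z^2$ by
\[
\varphi(p,q)=\bigl(p+q,\ q+g(p+q)\bigr).
\]
It acts on homology by $\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$. A point is fixed when $q\in\Z$ and $g(p)\in\Z$, so the fixed points are $(0,0)$ and $(\pm\frac14,0)$. The trace of $d\varphi$ at a fixed point is $2+g'(p)$, which exceeds $2$ at $(\pm\frac14,0)$. Near the origin $\varphi$ is linear with trace $1$. In suitable linear symplectic coordinates it is a rotation of order six there.

Let $Y_\varphi$ be the mapping torus of $\varphi$, with base coordinate $y$, and put
\[
V=S^1_x\times Y_\varphi,\qquad \omega_V=dx\wedge dy+dp\wedge dq .
\]
The fixed points give closed curves $\gamma_0,\gamma_\pm\subset Y_\varphi$. Their products with $S^1_x$ are sections $\tau_0,\tau_\pm$ of the projection from $V$ to the $(x,y)$-torus.

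Define $J_V$ by $J_V\partial_x=\partial_y$ together with a family $j_y$ of compatible complex structures on the fibers. Near the origin take $j_y$ to be the constant structure preserved by the rotation. Then $\Psi_\rho$ identifies a neighborhood of $\tau_0$ with the local model, and $J_V$ with $J^\rho$, for some $\rho\equiv\pm\frac16\pmod 1$. We are free to change $\rho$ by an integer, and we now fix this choice.

Let $M$ be the complement of a small tube around $\gamma_0$ in $Y_\varphi$. It is the punctured torus bundle with monodromy of trace $3$, that is, the exterior of the figure-eight knot. On $\partial M$ let $\lambda$ be the $\theta$-circle and $\sigma$ the $y$-circle of the model. The curve $\lambda$ bounds a fiber, and $\sigma,\gamma_+,\gamma_-$ represent the same generator of $H_1(M)=\Z$.

Choose $2$-chains $S_\pm$ in $M$ with $\partial S_\pm=\gamma_\pm-\sigma$. Both $S_+\cdot\gamma_-$ and $S_-\cdot\gamma_+$ equal the linking number of $\gamma_+$ and $\gamma_-$ in the homology sphere obtained by filling $M$ along $\sigma$. Changing $\rho$ by one changes $\sigma$ by $\pm\lambda$ and $S_\pm$ by a fiber, so it changes this number by $\pm1$. We choose $\rho$ so that
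\begin{equation}\label{normal}
S_+\cdot\gamma_-=S_-\cdot\gamma_+=0 .
\end{equation}

\begin{lem}\label{Vtori}
The only $J_V$-holomorphic tori in $S^1\times M$ homologous to $\tau_+$ are $\tau_+$ and $\tau_-$. Both are regular, with sign $-1$.
\end{lem}

\begin{proof}
We follow \cite{IP}. The closed form $dp\wedge dq$ is nonnegative on complex lines, and vanishes only on the horizontal line spanned by $\partial_x,\partial_y$. Its integral over $\tau_+$ is zero. So a holomorphic torus homologous to $\tau_+$ is horizontal. Having degree one over the base, it comes from a fixed point of $\varphi$.

The normal operator of such a torus is $\partial_x+j_y\partial_y$. The two summands commute, the first is skew-adjoint, and the second is self-adjoint. The kernel therefore consists of the vectors fixed by $d\varphi$, and it is zero for $\tau_\pm$. A matrix of trace greater than $2$ can be joined in $SL_2(\R)$ to a nontrivial rotation by a path which crosses $\{\operatorname{trace}=2\}$ once, transversely and away from the identity. The corresponding path of operators ends at a complex linear one and has one simple crossing. So the sign is $-1$.
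\end{proof}

\subsection{The sums}

Let $(X,\omega)$ be as in Theorem \ref{general}, and let $F$ be the given torus. Its class is primitive, since its complement is simply connected. Rescale $\omega$ so that $F$ has area one, and choose a framing of $F$. Take $\delta$ small enough that both $F$ and $\tau_0$ have model neighborhoods $\{r\leq4\delta\}$.

For $n\in\Z$, remove $\{r\leq\delta\}$ from $X$ and from $V$. Glue the two regions $\{\delta<r<2\delta\}$ by the symplectomorphism
\[
G_n(x,y,r,\theta)=\Psi_n(x,\,y,\,3\delta-r,\,-\theta).
\]
The result $(X_n,\omega_n)$ is a symplectic sum in the sense of Gompf \cite{G}.

Write $X^\circ=X\setminus\{r<3\delta\}$, and let $F'=\{r=3\delta,\ \theta=0\}$ be a parallel copy of $F$. Smoothly,
\[
X_n=X^\circ\cup(S^1\times M).
\]
The meridian of $F$ is glued to $-\lambda$, and $F'$ is glued to $S^1\times(\sigma+n\lambda)$. Put $T=[F']=[\tau_\pm]\in H_2(X_n)$.

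\begin{lem}\label{topology}
The manifolds $X_n$ are minimal, homeomorphic to $X$, and pairwise SW-equivalent. There are isometries $H_2(X_n)\cong H_2(X)$, compatible with the inclusions of $X^\circ$, under which
\begin{equation}\label{SW}
SW_{X_n}=\pm\,SW_X\cdot\bigl(e^{2T}-3+e^{-2T}\bigr).
\end{equation}
\end{lem}

\begin{proof}
The piece $X^\circ$ is simply connected, and $\pi_1(S^1\times M)$ is normally generated by loops in the boundary. So $X_n$ is simply connected.

Collapse the complement of a collar in each fiber of $M$ to a point. This maps $M$ to a solid torus and induces an isomorphism on homology. It gives a degree one map $X_n\to X$ which is the identity on $X^\circ$, and which is a homology isomorphism by the Mayer--Vietoris sequence. By Freedman's theorem \cite{F}, the resulting isometry is induced by a homeomorphism.

A symplectic sum of minimal manifolds along surfaces of positive genus is minimal \cite{U}. Equation \eqref{SW} is the knot surgery formula, which holds for any gluing that takes the meridian of the torus to the longitude of the knot \cite{FS1,T4}.Classes orthogonal to $T$ are represented in $X^\circ$. Hence $[\omega_n]=[\omega]+c_nT$ for some $c_n\in\R$, and $[\omega_n]^2=[\omega]^2+2c_n$. The volume of $X_n$ does not depend on $n$, so neither does $c_n$. Finally, the canonical class is the unique class in the support of $SW$ which maximizes the pairing with the symplectic class \cite{T2}. It too is independent of $n$.
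\end{proof}\section{Finding the Tori}\label{tori}

\subsection{The almost complex structure}

Fix $\epsilon\notin\Z$. Let $J_X$ be a compatible structure on $X$ which equals $J^\epsilon$ on $\{r\leq4\delta\}$.

The map $G_n$ is affine in the model coordinates. It changes slopes by a sign and an integer vector, so it takes barriers to barriers. Lemma \ref{interpolate} thus gives a compatible structure $J_n$ on $X_n$ which equals $J_X$ and $J_V$ on the two sides of the gluing region, and which is a barrier along the entire neck.

We choose $J_X$ generically on $X\setminus\{r\leq4\delta\}$. This makes every simple holomorphic curve meeting that open set Fredholm regular, simultaneously for $J_X$ and for the countably many $J_n$.

Let $\cS$ be the set of $J_X$-holomorphic tori in the class $[F]$ other than $F$. By Lemma \ref{barrier}, applied to $\{0<r<4\delta\}$, they lie in the interior of $X^\circ$. By the last step of its proof, none lies in the level $\{r=4\delta\}$, so all of them are regular.

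The spaces $T^2\times D^2$ and $S^1\times M$ are aspherical, so any nonconstant holomorphic sphere would meet the region where $J_X$ is generic. By Lemma \ref{spheres} there are none, either in $X$ or in $X_n$. Thus $J_X$ is regular. Since $F$ has sign $+1$,
\begin{equation}\label{count}
\sum_{u\in\cS}\operatorname{sign}(u)=N(X,[F])-1 .
\end{equation}

In $X_n$ the rim tori of $F$ are null-homologous, so Lemma \ref{barrier} applies there as well. Every $J_n$-holomorphic torus in the class $T$ lies on one side of the neck. Those in $X^\circ$ are the elements of $\cS$, by Lemma \ref{topology}. Those on the other side are $\tau_\pm$, by Lemma \ref{Vtori} and because $H_2(S^1\times M)$ is generated by $[\tau_+]$. Hence $J_n$ is regular, and
\begin{equation}\label{list}
\cM(J_n)=\cS\cup\{\tau_+,\tau_-\},\qquad N(X_n,T)=N(X,[F])-3 .
\end{equation}

\subsection{The linking numbers}

For $u\in\cS$ put $a(u)=\ell(u,F';F)\in H_1(F)=\Z^2$, computed in $X$. Let $e\in\Z^2$ be the class of the $x$-circle, with an orientation to be fixed in the proof below.

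\begin{lem}\label{linking}
In the configuration $\cM(J_n)$, the value of $d$ on a triple containing at most one of $\tau_\pm$ is independent of $n$. Moreover, for distinct $u,v\in\cS$,
\begin{align*}
d(u,v;\tau_\pm)&=\dv\bigl(a(u)-a(v)\bigr),\\
d(\tau_+,\tau_-;u)&=0,\\
d(\tau_\pm,u;\tau_\mp)&=\dv\bigl(ne-a(u)\bigr).
\end{align*}
\end{lem}

\begin{proof}
We exhibit $3$-chains bounded by $u-F'$ and by $\tau_\pm-F'$. All the linking classes are obtained from these chains by subtraction.

In $X^\circ$ there is a chain from $u-F'$ to the rim torus over $a(u)$ in $\partial X^\circ$, and it does not depend on $n$. This rim torus bounds a chain in $S^1\times M$, namely the preimage of a $1$-cycle of class $a(u)$ in the $(x,y)$-torus. The latter chain meets each section $\tau_\pm$ in the class $a(u)$, up to one overall sign.

Let $P$ be a fiber of $M$, oriented so that $\partial P=\lambda$. The chain
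\[
S^1\times(S_\pm-nP)
\]
has boundary $\tau_\pm-F'$, up to orientation. It lies in $S^1\times M$, so it misses every element of $\cS$. By \eqref{normal}, and because $\gamma_\mp$ crosses $P$ once, it meets $\tau_\mp$ in $n$ times the $x$-circle. The orientation of this circle is the same for both choices of sign, and we use it to orient $e$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{kummer}

Let $X$ be the Kummer surface of $E\times E$, where $E=\mathbb C/(\Z+i\Z)$. Give it a K\"ahler form which is the flat product form away from the sixteen exceptional curves. The projection to the second factor makes $X$ an elliptic surface with a section. Let $F$ be a smooth fiber in the flat region. Its meridian bounds the punctured section, so its complement is simply connected. Using the product framing of $F$, put
\[
Z_n=X_n,\qquad n\geq0 .
\]
By Lemma \ref{topology}, these manifolds are homeomorphic to K3 and pairwise SW-equivalent.

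Near $F$ the integrable complex structure $I$ equals $J^0$. So for small $\epsilon$ we can take $J_X$ as close to $I$ as we wish. We claim that then
\begin{equation}\label{azero}
a(u)=0\quad\text{for every }u\in\cS .
\end{equation}
If not, there are such structures converging to $I$, with tori $u_k$ satisfying $a(u_k)\neq0$. These tori avoid $\{r<4\delta\}$. A subsequence converges in the sense of Gromov to an effective divisor in the class $[F]$, that is, to a fiber. For large $k$ the torus $u_k$ is homologous to this fiber inside $X^\circ$. But all the fibers in $X^\circ$ are homologous there to $F'$. This proves \eqref{azero}.

The K\"ahler manifold $X$ can be deformed to a K3 surface containing no curves, so $N(X,[F])=0$. By \eqref{count}, the signs in $\cS$ add up to $-1$.

By Lemma \ref{linking} and \eqref{azero},
\begin{equation}\label{values}
d(\tau_\pm,u;\tau_\mp)=n,\qquad d(u,v;\tau_\pm)=d(\tau_+,\tau_-;u)=0 .
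\end{equation}
In particular, whether two elements of $\cS$ are twins does not depend on $n$, and this remains true after deleting elements of $\cS$. Delete such pairs for as long as possible, in the same way for every $n$. What remains of $\cS$ is a set $\cS'$ whose signs add up to $-1$.

For $n\geq1$ the configuration $\cS'\cup\{\tau_+,\tau_-\}$ is reduced. Indeed, $\tau_+$ and $\tau_-$ are both negative, so a twin of $\tau_\pm$ would be a positive element $w\in\cS'$. Choose a negative element $u\in\cS'$. Then
\[
d(\tau_\pm,u;\tau_\mp)=n\neq0=d(w,u;\tau_\mp),
\]
so $w$ is not a twin of $\tau_\pm$.

Let $D_n$ be the sum of $d$ over all ordered triples in $\cR(Z_n,\omega_n,T)$, and let $D$ be the corresponding sum for $\cS'$. By \eqref{values},
\[
D_n=D+4\,|\cS'|\,n\qquad(n\geq1).
\]
For $n=0$, further deletions can only lower the sum, so $D_0\leq D$. The numbers $D_n$ are therefore all different.

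Suppose $f:Z_n\to Z_m$ is a deformation equivalence. Since $SW_X=\pm1$, equation \eqref{SW} gives $f_*T=\pm T$. By Theorem \ref{inv},
\[
\cR(Z_n,\omega_n,T)\cong\cR(Z_m,\omega_m,f_*T).
\]
The left side is nonempty, since its signs add up to $-3$. The class $-T$ has negative area and so contains no curves. Thus $f_*T=T$, whence $D_n=D_m$ and $n=m$. \qed

\subsection{Proof of Theorem \ref{general}}

We first arrange that $N(X,[F])\leq0$. Take the integer $k$ for which $\sigma+k\lambda$ is the meridian of the figure-eight knot. Consider the symplectic torus $F''=\{r=\frac72\delta,\ \theta=0\}$ in $X_k$.

The complement of a tube around $F''$ is the union of three pieces: the simply connected manifold $X\setminus\{r<4\delta\}$, the product of $T^2$ with a pair of pants, and $S^1\times M$. The first piece kills $\pi_1(T^2)$. This kills the $x$-circle and the meridian of the knot, hence all of $\pi_1(S^1\times M)$. Two boundary circles of the pair of pants are now trivial, so the complement is simply connected.

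Thus $(X_k,F'')$ satisfies the hypotheses of the theorem, and $X_k$ is homeomorphic to $X$. By \eqref{list}, its count of tori is lower by $3$. After finitely many such replacements we have $N(X,[F])\leq0$.

By \eqref{count}, there is now some $a_0\in\Z^2$ such that the elements of $\cS$ with $a(u)=a_0$ have negative total sign. A change of the framing of $F$ adds an arbitrary constant to $a$. It takes the barrier $J_X$ to a barrier, so \eqref{list} and Lemma \ref{linking} remain valid with the same $J_X$. We may therefore assume that the signs in
\[
\cS^0=\{u\in\cS\mid a(u)=0\}
\]
have negative sum.

Let $n$ be larger than twice the absolute value of every coordinate of every $a(u)$. By Lemma \ref{linking},
\begin{equation}\label{detect}
d(\tau_\pm,u;\tau_\mp)=n\iff u\in\cS^0,\qquad\text{and}\qquad d(u,v;\tau_\pm)<n .
\end{equation}
We claim that at every stage of the reduction of $\cM(J_n)$, both $\tau_\pm$ remain, and the remaining part of $\cS^0$ has negative total sign.

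Suppose this holds at some stage. By \eqref{detect}, two twins in $\cS$ either both lie in $\cS^0$ or both do not, so deleting them preserves the claim. A twin of $\tau_\pm$ would be a positive element $w\in\cS$. For a remaining negative $u\in\cS^0$, \eqref{detect} gives $d(\tau_\pm,u;\tau_\mp)\neq d(w,u;\tau_\mp)$. So there is no such twin, and the claim follows.

Consequently, for all large $n$, the number $n$ is a value of $d$ on $\cR(X_n,\omega_n,T)$.

Now fix $m$. The Laurent polynomial $SW_{X_m}$ is nonzero \cite{T1}. By unique factorization, it is divisible by $e^{2A}-3+e^{-2A}$ for only finitely many primitive classes $A$. By \eqref{SW}, a deformation equivalence $X_n\to X_m$ must send $T$ to one of these classes. Each corresponding configuration $\cR(X_m,\omega_m,A)$ is finite, so by Theorem \ref{inv} only finitely many $n$ can occur.

The $X_n$ therefore fall into infinitely many deformation classes. Lemma \ref{topology} supplies the remaining assertions. \qed

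\section{Appendix. Spheres and Compactness}

Throughout this section $(X,\omega,A)$ satisfies Assumption \ref{adm}.

\begin{lem}\label{spheres}
For any compatible $J$, every simple $J$-holomorphic sphere has Fredholm index at most $-2$. Consequently there are no nonconstant spheres for a generic $J$, or along a generic path whose endpoints have none.
\end{lem}

\begin{proof}
A sphere $S$ has index $2c_1(S)-2$, so we must exclude $c_1(S)\geq1$. In that case the adjunction inequality gives $S\cdot S\geq c_1(S)-2\geq-1$.

If $S\cdot S=-1$, then equality holds and $S$ is embedded, contradicting minimality. If $S\cdot S\geq0$, then $S$ pairs nonnegatively with every $J$-holomorphic curve. Since $b^+>1$, the class $-c_1$ is represented by such a curve, possibly empty \cite{Tbook}. Hence $c_1(S)\leq0$, again a contradiction.

Simple curves of index at most $-2$ do not occur in generic families with at most one parameter \cite{MS}. Every nonconstant sphere covers a simple one.
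\end{proof}

\begin{lem}\label{compact}
Let $(\omega_k,J_k)$ converge smoothly to $(\omega,J)$, and suppose that there are no nonconstant $J$-holomorphic spheres. Then every sequence $\tau_k\in\cM(J_k)$ has a subsequence converging smoothly to an element of $\cM(J)$.
\end{lem}

\begin{proof}
The areas $\omega_k(A)$ are bounded, so a subsequence converges to a stable map of arithmetic genus one in the class $A$. Some component is nonconstant, and it cannot be rational. It is therefore a smooth torus. Any other components would form trees of constant spheres, which stability forbids.

The limit is thus a map from a smooth torus, and the convergence is smooth. As $A$ is primitive the map is simple, and by adjunction it is an embedding.
\end{proof}

\end{document}
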